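# Collapsing a fixed manifold to a limit that is nowhere a manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $n>k\ge4$ we construct metrics with $\mathrm{Ric}>n-1$ on $S^n$ that converge to a $k$-rectifiable space with no manifold point. The limit can be contractible and locally contractible. Previous examples with fixed topology required $k\ge6$ and $n\ge k+2$. We also extend Zhou's theorem on $X^k\times S^2$ to $k=5$, and obtain nowhere-manifold limits of $4$-manifolds of varying topology. An inequality for second Betti numbers shows that the topology must vary in these last examples.

## 1. Known and new results

Manifolds are smooth and connected. A *Ricci limit* is a pointed Gromov–Hausdorff limit $Y$ of complete $n$-manifolds with $\mathrm{Ric}\ge\lambda$. By [CC, CN1] there is a unique integer $k=\dim Y$ such that almost every point, for any renormalized limit measure, has tangent cone $\mathbb R^k$. Moreover, $Y$ is $k$-rectifiable. We use the following terms.

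- $Y$ is *nowhere a manifold* if no nonempty open subset is a topological manifold of any dimension, with or without boundary.
- For $j\ge1$, $H_j(Y)$ is *everywhere infinite* if the image of $H_j(U;\mathbb Z)\to H_j(Y;\mathbb Z)$ has infinite rank for every nonempty open $U$. Then $Y$ is nowhere a manifold.
- $\mathcal L(M,\lambda)$ is the class of Gromov–Hausdorff limits of complete metrics with $\mathrm{Ric}>\lambda$ on the fixed manifold $M$.

### Previous results

A Ricci limit is a manifold on an open dense set if $k=n$ [CC], if $k=1$ [Ho, Ch], or if $k=2$ (Bruè–Deng [BD]).

Hupp–Naber–Wang [HNW] constructed nowhere-manifold limits with $(n,k)=(6,4)$. Zhou [Z1] constructed them with $n=k+2$ for every $k\ge3$. In both constructions the approximating manifolds have unbounded topology. Hupp–Naber–Wang asked whether there is an open dense manifold subset when the approximating manifolds have bounded homology (their Question 1.1), or when the limit does (Question 1.2).

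The best previous result on Question 1.1 is due to Zhou [Z2]. If $(X^k,h)$ is complete, $\mathrm{Ric}_h>\lambda$ and $k\ge6$, then arbitrarily close to $X$ there is a $k$-dimensional $Y\in\mathcal L(X\times S^2,\lambda)$ with $H_3(Y)$ everywhere infinite.

### New results

In Theorems 1 and 2, $(X^k,h)$ is complete without boundary, $\mathrm{Ric}_h>\lambda$, and $\epsilon>0$.

**Theorem 1.** *Let $k\ge4$. Let $q\ge2$, or let $q=1$ and $\lambda<0$. Put*
$$M^{k+q}=\big((X\setminus\operatorname{int}D^k)\times S^q\big)\cup\big(S^{k-1}\times D^{q+1}\big).$$
*There is $Y\in\mathcal L(M,\lambda)$ with $\dim Y=k$ and $d_{GH}(X,Y)\le\epsilon$, such that $H_{k-1}(Y)$ is everywhere infinite and the Čech cohomology $\check H^{k-1}(Y;\mathbb R)$ is infinite-dimensional.*

*For $k=3$ the same holds with $M$ replaced by a sequence of $(3+q)$-manifolds.*

**Theorem 2.** *Let $k\ge5$ and $q\ge2$. There is $Y\in\mathcal L(X\times S^q,\lambda)$ with $\dim Y=k$ and $d_{GH}(X,Y)\le\epsilon$, such that $H_j(Y)$ is everywhere infinite for all $3\le j\le k-2$.*

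**Theorem 3.** *(a) For all $n>k\ge4$ there is a contractible, locally contractible $Y\in\mathcal L(S^n,n-1)$ with $\dim Y=k$ that is nowhere a manifold.*

*(b) There is a sequence of closed $4$-manifolds with $\mathrm{Ric}>3$ whose limit has dimension $3$ and is nowhere a manifold.*

**Theorem 4.** *If closed $n$-manifolds $M_i$ with $\mathrm{Ric}\ge\lambda$ converge to a compact space $Y$, then*
$$\dim_{\mathbb R}\check H^2(Y;\mathbb R)\le\liminf_i b_2(M_i)+n-\dim Y.$$

Theorem 2 contains the main theorem of [Z2]. Theorem 3(a) lowers the dimension of the fixed manifold from $8$ to $5$. It answers Question 1.1 negatively for all $n>k\ge4$, including the least possible codimension $n-k=1$. It also answers Question 1.2 negatively, even among locally contractible spaces.

Dimension $4$ in Theorem 3(b) is the least possible, by the positive results above. Theorem 4 is an equality for the Hopf collapse $S^3\to S^2$. It shows that the fixed-manifold statement of Theorem 1 is false for closed $X$ of dimension $3$.

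I do not settle Question 1.1 for $k=3<n$, which is now its only open case. I also do not know whether Theorem 2 holds for $k=4$.

### Method and credit

We make holes as in [Z1], and then join them by tunnels so thin that they disappear in the limit. The tunnels cancel the topology of the holes. The main tool is a drilling lemma that needs only a circle as fibre.

The iteration of warped surgeries comes from [HNW], and the pinching of spheres from [Z2]. Gluing in Schwarzschild metrics goes back to Anderson [A], and slowly varying cone links appear in [CN2]. See [SY, RT] for related surgeries and [Za] for an inequality concerning $b_1$.

## 2. Preliminaries

We use two results on Ricci limits.

**(F1)** (Honda; see [KL, §1].) For fixed $n$ and $\lambda$, $\dim Y$ is lower semicontinuous under pointed Gromov–Hausdorff convergence.

**(F2)** (Naber–Zhang [NZ, §1.1 and Appendix A], refining [KW].) Suppose $(M_i^n,x_i)\to(Y,y)$ with $\mathrm{Ric}\ge-(n-1)$, and let $0<R\le1$. There is $r>0$ such that, for large $i$, the image of $\pi_1(B_r(x_i))\to\pi_1(B_R(x_i))$ has a finite-index nilpotent subgroup of rank at most $n-\dim Y$.

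Our constructions converge in the unpointed Gromov–Hausdorff distance, even for noncompact spaces. The class $\mathcal L(M,\lambda)$ is closed under such limits, by a diagonal argument.

Every $Y$ constructed below is a limit of Ricci limits $Y_0,Y_1,\dots$, with fixed $n$ and $\lambda$, each having an open subset that is a Riemannian $k$-manifold. So $\dim Y_j=k$, and $\dim Y\le k$ by (F1). Moreover $Y_0$ is fixed and $d_{GH}(Y,Y_0)\le\epsilon$. By (F1) again, $\dim Y\ge k$ once $\epsilon$ is small, as we may assume. This proves all the dimension assertions.

### Admissible triples

For a metric $h$ and a positive function $f$, put
$$\mathcal R(h,f)=\mathrm{Ric}_h-\frac{\nabla^2f}{f},\qquad \mathcal S(h,f)=-\frac{\Delta f}{f}.$$
These are the horizontal and vertical Ricci curvatures of $h+f^2d\theta^2$. Call $(B^k,h,f)$ *$(\lambda,\mu)$-admissible* if:

- $h$ is complete, and $\partial B$ is compact and strictly convex, or empty;
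- $f$ is smooth, positive on all of $B$, and constant outside a compact set;
- $\mathcal R>\lambda h$ and $\mathcal S>\mu$.

Let $\Psi$ be a smooth function that is positive in the interior of $B$ and vanishes on $\partial B$ with nonzero differential. Define
$$M_q(B)=\{(b,v)\in B\times\mathbb R^{q+1}:|v|^2=\Psi(b)\}.$$
The ratio of two such functions is smooth and positive. Hence the diffeomorphism type of $M_q(B)$ depends only on $B$ and $q$. In particular, $M_q(X)=X\times S^q$, $M_q(D^k)=S^{k+q}$, and $M_q(X\setminus\operatorname{int}D^k)$ is the manifold of Theorem 1.

**Lemma 5.** *Let $(B,h,f)$ be $(\lambda,\mu)$-admissible. Suppose $q\ge2$, or $q=1$ and $\mu\ge\lambda$. Then $(B,h)\in\mathcal L(M_q(B),\lambda)$.*

*Proof.* Put $\phi_0=f^{1/q}$. Then $\mathrm{Ric}_h-q\nabla^2\phi_0/\phi_0\ge\mathcal R>\lambda h$. If $\partial B=\emptyset$, take $\phi=\phi_0$ below and ignore the collar.

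*The defining function.* Let $x$ be the distance to $\partial B$. On a thin collar, $-\nabla^2x$ is positive definite on the level sets of $x$. So for large $A$ the tensors
$$T_j=A\,dx^2-\nabla^2x-j\,dx\odot d\log\phi_0,\qquad j=2,4,$$
are positive definite there. Here $\alpha\odot\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$.

Let $\chi_0(x)=\sqrt{1-e^{-Ax}}$. Let $\xi\ge0$ be a nonincreasing cutoff, equal to $1$ near $0$ and supported in the collar. Define $\chi(0)=0$ and $\chi'=\xi\chi_0'$. Since $e^{Ax}\chi'$ is nonincreasing, $-\chi''\ge A\chi'\ge0$. Thus $\phi=\phi_0\chi(x)$ satisfies
$$-\frac{\nabla^2\phi}{\phi}\ge-\frac{\nabla^2\phi_0}{\phi_0}+\frac{\chi'}{\chi}T_2\ge-\frac{\nabla^2\phi_0}{\phi_0}\tag{1}$$
in the interior.

The function $\Psi=\phi^2$ is a smooth defining function, and $-\nabla^2\Psi=A\phi_0^2T_4$ on $\partial B$. Hence $-\nabla^2\Psi\ge Kh$ near $\partial B$ for some $K>0$. Give $M_q(B)=\{\delta^{-2}|v|^2-\Psi=0\}$ the metric $g_\delta$ induced from $B\times\mathbb R^{q+1}$.

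*Curvature near the boundary.* The gradient of $\delta^{-2}|v|^2-\Psi$ has length $N$, where $N^2=4\delta^{-2}\Psi+|d\Psi|^2$. For small $\delta$, all principal curvatures $\kappa_i$ near $\partial B$ are at least $K/N$. The largest is at least $2/(\delta^2N)$, as one sees on a vector tangent to the $\mathbb R^{q+1}$ factor. Therefore
$$\kappa_i\sum_{j\ne i}\kappa_j\ge\frac{2K}{4\Psi+\delta^2|d\Psi|^2}.$$
The ambient curvature is bounded there. By the Gauss equation there is $\Psi_0>0$ such that $\mathrm{Ric}_{g_\delta}>\lambda$ on $\{\Psi\le\Psi_0\}$ for all small $\delta$.

*Curvature elsewhere.* On $\{\Psi\ge\Psi_0\}$ we have $g_\delta=h_\delta+\delta^2\phi^2g_{S^q}$, where $h_\delta=h+\delta^2d\phi^2$. Here $h_\delta\to h$ smoothly, with equality outside a compact set. The horizontal and vertical Ricci curvatures, computed using $h_\delta$, are
$$\mathrm{Ric}_{h_\delta}-q\frac{\nabla^2\phi}{\phi},\qquad (q-1)\frac{1-\delta^2|d\phi|^2}{\delta^2\phi^2}-\frac{\Delta\phi}{\phi}.$$
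For small $\delta$ the first exceeds $\lambda$, by (1). The second tends to $+\infty$ if $q\ge2$. If $q=1$, it exceeds $\lambda$ for small $\delta$ by the trace of (1).

*Convergence.* The projection to $B$ is $1$-Lipschitz and has fibres of diameter $O(\delta)$. Fix a small $x_1>0$. By convexity, the normal retraction onto $\{x\ge x_1\}$ does not increase $h$-length, and on that set $h_\delta\to h$. A normal segment in $\{x\le x_1\}$ has $h_\delta$-length at most $x_1+O(\delta)$, since $\phi$ has bounded variation along it. So the projection distorts distances by at most $2x_1+o(1)$. Since $x_1$ is arbitrary, this proves convergence. ∎

## 3. Drilling

**Lemma 6.** *Let $(B^k,h,f)$ be $(\lambda,\mu)$-admissible. Let $Z$ be either*

- *an interior point, with $k\ge3$; or*
- *an embedded arc that meets $\partial B$ exactly in its endpoints and is a normal geodesic near them, with $k\ge4$.*

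*For every neighbourhood $V$ of $Z$ and every $\epsilon>0$ there is a $(\lambda,\mu)$-admissible triple $(B',h',f')$ with the following properties. The manifold $B'$ is $B$ minus an open tubular neighbourhood of $Z$ with closure in $V$, with corners rounded. The data are unchanged outside $V$. Finally, the intrinsic distances satisfy*
$$d\le d'\le d+\epsilon\ \text{ on }B',\qquad B'\text{ is }\epsilon\text{-dense in }(B,d).\tag{2}$$

*Proof.* Let $c\ge3$ be the codimension of $Z$.

**Step 1: coordinates.** Suppose $Z$ is an arc of length $L$, and let $x$ be the distance to $\partial B$. Choose a function $z$ near $Z$ whose gradient along $Z$ is the unit tangent, and which equals $x$ near one end and $L-x$ near the other. Complete it to coordinates $(z,\bar y)$ with $Z=\{\bar y=0\}$ and $h=dz^2+|d\bar y|^2$ along $Z$.

Let $\nu$ be the inward unit normal of $\partial B$. Then $\nu(\log|\bar y|)$ is bounded near the two ends. Put $y=\bar y/\kappa(z)$ and $r=|y|$, where $\kappa>0$ decreases fast enough in the inward direction at both ends. We obtain
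$$h=dz^2+\kappa(z)^2|dy|^2\ \text{ along }Z,\qquad \nu(r)\ge0\ \text{ on }\partial B.\tag{3}$$
Put $h^\perp=h-dz^2/|dz|_h^2\ge0$. If $Z$ is a point, use normal coordinates $y$, omit $z$, and take $\kappa=1$ and $h^\perp=h$.

We work on $s<r\le\rho$, where $0<s\ll\rho\le1$ and $\{r\le\rho\}\subset V$. Estimates refer to coordinate components. Their constants are independent of $s$ and of small $\rho$.

**Step 2: inserting a Schwarzschild metric.** Put
$$U=(s/r)^{c-2},\qquad\Phi=(1+U)^{2/(c-2)},\qquad F=\frac{1-U}{1+U},$$
$$\hat h=h+(\Phi^2-1)h^\perp,\qquad\hat f=fF.$$
At a given point, freeze the value $\kappa_0$ of $\kappa$ and compare with
$$h_0=dz^2+\kappa_0^2\Phi^2|dy|^2,\qquad g_0=h_0+F^2d\theta^2.$$
Apart from the flat factor $dz^2$, $g_0$ is the Riemannian Schwarzschild–Tangherlini metric in isotropic coordinates. It is Ricci flat, so $\mathcal R(h_0,F)=0$ and $\mathcal S(h_0,F)=0$.

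For $j\le2$, the $j$-th derivatives of $\Phi^2-1$ and $F-1$ are $O(Ur^{-j})$. At the given point, (3) therefore gives
$$\hat h=h+O(U)=h_0+O(r),$$
$$\partial\hat h=\partial h+\partial h_0+O(U),\qquad \partial^2\hat h=\partial^2h+\partial^2h_0+O(U/r).$$
The Ricci tensor is a sum of terms linear in second derivatives and terms quadratic in first derivatives, with coefficients smooth in the metric. Hence
$$\mathrm{Ric}_{\hat h}=\mathrm{Ric}_h+\mathrm{Ric}_{h_0}+O(U/r).$$
The Christoffel symbols satisfy $\hat\Gamma=\Gamma+O(U/r)=\Gamma_0+O(1)$. Hence
$$\frac{\hat\nabla^2\hat f}{\hat f}=\frac{\nabla^2f}{f}+\frac{\nabla_0^2F}{F}+O\Big(\frac U{rF}\Big).$$
Combining these estimates, and taking the trace of the last one, gives
$$\mathcal R(\hat h,\hat f)=\mathcal R(h,f)+O\Big(\frac U{rF}\Big),\qquad \mathcal S(\hat h,\hat f)=\mathcal S(h,f)+O\Big(\frac U{rF}\Big).\tag{4}$$

**Step 3: absorbing the error.** We have
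$$r\Phi_r/\Phi=F-1,\qquad rF_r=\tfrac12(c-2)(1-F^2).$$
So the Hessian of $r$ for $g_0$ has eigenvalues $|dr|^2/r$ times
$$0,\qquad 1-F,\qquad F,\qquad \frac{(c-2)(1-F^2)}{2F}\tag{5}$$
in the $z$, radial, spherical and $\theta$ directions. These are nonnegative, and $\Delta r\ge|dr|^2/(2rF)$.

Put $\beta=1-\frac1{4k}$ and $G=r^\beta$. For $g_0$ it follows that
$$(k-1)\nabla^2G+(\Delta G)g_0\ge\beta r^{\beta-2}|dr|^2\Big(\frac1{2F}-k(1-\beta)\Big)g_0\ge\frac{\beta r^{\beta-2}|dr|^2}{4F}\,g_0.\tag{6}$$

Now replace $g_0$ by $\hat g=\hat h+\hat f^2d\theta^2$. The horizontal Hessian of $G$ changes by $O(r^{\beta-1})$. Its vertical eigenvalue becomes $\langle dG,d\log(fF)\rangle_{\hat h}$, a change of $O(r^{\beta-1}/F)$. So (6) holds for $\hat g$ up to an error of norm $O(1/(rF))$.

Set
$$\eta=s^{(1-\beta)/2},\qquad\varphi=\eta(1-G)\ge0,\qquad \tilde h=e^{2\varphi}\hat h,\qquad\tilde f=e^\varphi\hat f.$$
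The conformal change formula in dimension $k+1$ gives
$$\mathrm{Ric}_{e^{2\varphi}\hat g}=\mathrm{Ric}_{\hat g}+\eta\big((k-1)\nabla^2G+(\Delta G)\hat g\big)+O(\eta^2r^{2\beta-2}).$$
By (4) and (6), there are constants $c_1,C>0$ with
$$\mathcal R(\tilde h,\tilde f)-\lambda\tilde h\ge\mathcal R(h,f)-\lambda h+Eh,\qquad \mathcal S(\tilde h,\tilde f)\ge\mathcal S(h,f)+E,$$
where
$$E=\frac1F\Big(c_1\eta r^{\beta-2}-C\,\frac{U+\eta}{r}\Big).$$

Fix $\rho$ with $C\rho^{1-\beta}\le c_1/2$. Since $U\le(s/r)^{1-\beta}=\eta^2r^{\beta-1}$, we have $E\ge0$ for small $s$. Both strict curvature inequalities therefore hold on $s<r\le\rho$.

On $\rho/2\le r\le\rho$, the pair $(\tilde h,\tilde f)$ tends smoothly to $(h,f)$ as $s\to0$. Interpolate there with a fixed cutoff, and call the result $(h',f')$. For small $s$ this preserves the curvature inequalities, and $\partial B$ stays strictly convex in that region.

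**Step 4: convexity.** Near an end of the arc, write $h=dx^2+h_x$ in normal collar coordinates. Then $\tilde h=e^{2\varphi}(dx^2+\Phi^2h_x)$. At $x=0$ we have $\partial_xh_x<0$. Also $e^\varphi\Phi$ is decreasing in $r$, and $\partial_xr\ge0$ by (3). Thus $\partial_x(e^{2\varphi}\Phi^2h_x)<0$ at $x=0$. The old boundary therefore remains strictly convex.

The metric $\tilde h$ is smooth up to $r=s$. By (5), this hypersurface is totally geodesic for $h_0$. On its tangent spaces,
$$\tilde\nabla^2r=\hat\nabla^2r+\langle d\varphi,dr\rangle_{\hat h}\,\hat h=O(1)-\beta\eta^{-1}|dr|_{\hat h}^2\,\hat h,$$
which is negative definite for small $s$. Hence, for some $s'\in(s,2s)$, the region $\{r\ge s'\}$ is strictly convex along $r=s'$. On this region $f'>0$. Remove $\{r<s'\}$.

In the arc case, two strictly convex faces meet transversally along a compact corner. For large $K$, their defining functions $u_1=e^{-Kx}-1$ and $u_2=e^{K(s'-r)}-1$ are strictly convex near it. Replace the condition $\max(u_1,u_2)\le0$ there by
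$$u_1+u_2+\omega(u_1-u_2)\le0,$$
where $\omega$ is smooth, convex, and equal to $|t|$ outside a sufficiently small interval. The left side is strictly convex and has nonzero differential. This gives $B'$, with smooth strictly convex boundary.

**Step 5: distances.** We have $h\le h'\le Ch$, and $h'\to h$ locally uniformly off $Z$ as $s\to0$. The density assertion and $d\le d'$ follow.

Fix a small $t>0$. A point of $B'$ with $r<t$ can be moved radially within $B'$ to $\{r=t\}$, along a curve of length $O(t)$. Curves in $B$ can be perturbed off $Z$ with arbitrarily small change of length. Applying this to pairs in a finite net shows that $d'\to d$ uniformly on $\{t\le r\le\rho\}$. So $d'\le d+\epsilon$ on $B'\cap\{r\le\rho\}$ for small $s$. For general points, apply this to the first and last points in $\{r\le\rho\}$ of a shortest $h$-path. ∎

Call a drilling that satisfies (2) a drilling *of size $\epsilon$*. Sizes add under composition.

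**Fingers.** Let $k\ge4$ and $\partial B\ne\emptyset$. Drill a point, and then drill an arc from the new boundary sphere to $\partial B$. The closure of the removed set is a $k$-ball meeting $\partial B$ in a $(k-1)$-disc. We call it a *finger*.

The remaining manifold $B'$ is diffeomorphic to $B$, because $B$ is recovered from it by attaching a cancelling pair of handles of indices $k-1$ and $k$. Also, $B$ strongly deformation retracts onto $B'$, with points of the finger moving inside the finger.

## 4. Proofs of Theorems 1 and 3

**Proposition 7.** *Let $(B_0^k,h_0,f_0)$ and $q$ satisfy the hypotheses of Lemma 5, with $\partial B_0\neq\emptyset$. In each case below there is a limit $Y$ of complete $(k+q)$-manifolds with $\mathrm{Ric}>\lambda$, arbitrarily close to $B_0$, with $\dim Y=k$ and the stated properties.*

*(a) If $k\ge3$: $H_{k-1}(Y)$ is everywhere infinite and $\check H^{k-1}(Y;\mathbb R)$ is infinite-dimensional. If $k\ge4$, then also $Y\in\mathcal L(M_q(B_0),\lambda)$.*

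*(b) If $k\ge4$ and $B_0$ is compact: $Y\in\mathcal L(M_q(B_0),\lambda)$, $Y$ is nowhere a manifold, and $Y$ is homeomorphic to a strong deformation retract of $B_0$.*

*Proof.* In both cases we construct $B_0\supset B_1\supset\cdots$, with distances $d_j$. Here $B_{j+1}$ comes from $B_j$ by finitely many drillings of total size $\epsilon_j\le2^{-j}$, and $\sum\epsilon_j$ is as small as we wish.

On $Y=\bigcap B_j$, the distances $d_j$ increase and converge uniformly to a complete distance $d_\infty$. It induces the subspace topology, since it is continuous and $d_\infty\ge d_0$. By (2), $Y$ is $\sum_{i\ge j}\epsilon_i$-dense in $B_j$. Thus
$$d_{GH}(B_j,Y)\le2\sum_{i\ge j}\epsilon_i.$$
By Lemma 5, $Y$ is a limit of metrics with $\mathrm{Ric}>\lambda$ on the manifolds $M_q(B_j)$.

**(a)** Let $O_0,O_1,\dots$ list a countable base of $B_0$, with each member repeated infinitely often. If $O_j$ meets $B_j$, drill a ball whose closure lies in $O_j\cap\operatorname{int}B_j$. Otherwise do nothing. The boundary spheres of these balls survive in $Y$, and every nonempty open subset of $Y$ contains infinitely many of them.

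Since $\partial B_0\ne\emptyset$, we have $H_k(B_0)=0$. So $H_k(B_0,B_j)\to H_{k-1}(B_j)$ is injective, with integer or real coefficients. The spheres made before stage $j$ are therefore independent in $H_{k-1}(B_j)$, and hence in $H_{k-1}(Y)$. Restricting dual cohomology classes from $B_j$ to $Y$ proves the assertion on Čech cohomology.

Now let $k\ge4$. In $B_j$, join the boundary spheres of all the holes to $\partial B_0$ by disjoint arcs. Drill these arcs with total size at most $2^{-j}$. The resulting admissible manifold $B_j'$ is $B_0$ minus finitely many fingers, so it is diffeomorphic to $B_0$. By (2), $B_j'\to Y$. Lemma 5 gives $Y\in\mathcal L(M_q(B_0),\lambda)$.

**(b)** This time we keep the fingers. To exclude manifolds of dimension less than $k$, we protect small copies of a fixed complex from drilling.

Let $K$ be the $(k-3)$-fold cone over the graph $K_{3,3}$. It has dimension $k-2$ and embeds linearly in $\mathbb R^k$. Its deleted join is
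$$S^1*S^1*S^0*\cdots*S^0=S^k.$$
A complex whose deleted join has $\mathbb Z_2$-index greater than $m$ does not embed in $\mathbb R^m$ [M, §5.5]. So $K$ does not embed in $\mathbb R^{k-1}$.

Suppose $B_j$ is given, together with a finite union $P_{j-1}\subset\operatorname{int}B_j$ of copies of $K$, each linear in some chart. We start with $P_{-1}=\emptyset$. Put $\ell_j=\max d_j(\cdot,\partial B_j)$, and proceed as follows.

1. Add finitely many copies of $K$ to obtain $P_j\subset\operatorname{int}B_j$, so that every $d_j$-ball of radius $2^{-j}$ contains a copy.
2. Drill very small balls, disjoint from $P_j$, at the points of a finite $2^{-j}$-dense subset of $B_j$ lying in $\operatorname{int}B_j\setminus P_j$.
3. Join the new spheres to $\partial B_j$ by disjoint, almost shortest arcs that avoid $P_j$. This is possible by general position, since $P_j$ has codimension two. Drill these arcs, again avoiding $P_j$.

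Call the result $B_{j+1}$. We can arrange that each finger has $d_0$-diameter at most $\ell_j+2^{-j}$. All the $B_j$ are diffeomorphic to $B_0$, so $Y\in\mathcal L(M_q(B_0),\lambda)$.

A shortest $d_j$-path from a point of $B_{j+1}$ to the nearest drilled point meets $\partial B_{j+1}$. Hence $\ell_{j+1}\le2^{-j}+\epsilon_j$. The deformation retractions $B_j\to B_{j+1}$ thus move points by summable amounts. Their infinite concatenation converges uniformly and is a strong deformation retraction of $B_0$ onto $Y$.

By step 2, $Y$ has empty interior in $B_0$. By invariance of domain, it contains no copy of $\mathbb R^m$ with $m\ge k$. By step 1, every nonempty open subset of $Y$ contains a copy of $K$, so it is not homeomorphic to $\mathbb R^m$ with $m<k$. Therefore $Y$ is nowhere a manifold. ∎

**Proof of Theorem 1.** The triple $(X,h,1)$ is $(\lambda,\mu)$-admissible for every $\mu<0$. If $q=1$, take $\mu=\lambda$. Drill one point, with small size, to obtain $B_0\cong X\setminus\operatorname{int}D^k$. Now apply Proposition 7(a). ∎

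**Proof of Theorem 3.** Let $B_0$ be a closed ball of radius $1$ in the unit sphere $S^k$. Let $f$ be the cosine of the distance to its centre. Then $\mathcal R=kh$ and $\mathcal S=k$, so the triple is $(1,1)$-admissible.

For (a), apply Proposition 7(b) with $q=n-k$. Here $M_q(B_0)=S^n$, and a retract of a ball is contractible and locally contractible. For (b), apply Proposition 7(a) with $k=3$ and $q=1$. Rescale to obtain the stated Ricci bounds. ∎

## 5. Proof of Theorem 2

In this section $k\ge5$, and only $\mathcal R$ matters. Write $w=\log f$, so that $\mathcal R=\mathrm{Ric}-\nabla^2w-dw^2$. We call $(h,w)$ a *weighted metric*.

For a further function $v$ and an integer $0\le p\le k$, put
$$\mathcal R_p=\mathcal R-p(\nabla^2v+dv^2).$$
For $p\ge2$, the tensor $\mathcal R$ of $(h+e^{2v}g_{S^p},w)$ equals $\mathcal R_p$ horizontally and has no mixed terms. Its vertical eigenvalue is
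$$(p-1)e^{-2v}-\Delta v-p|dv|^2-\langle dv,dw\rangle.\tag{7}$$
If $h=dr^2+a(r)^2g_{S^m}$ and $w,v$ are radial, the radial and spherical eigenvalues of $\mathcal R_p$ are
$$-m\frac{a''}a-w''-w'^2-p(v''+v'^2),\qquad -\frac{a''}a+(m-1)\frac{1-a'^2}{a^2}-\frac{a'}a(w'+pv').\tag{8}$$

### 5.1 Weighted cones

For a metric $\gamma$ on a closed $m$-manifold, let $C(\gamma)$ denote $dr^2+r^2\gamma$ with $w=\frac12\log r+\text{const}$. Then
$$\mathcal R=\frac{dr^2}{4r^2}+\mathrm{Ric}_\gamma-(m-\tfrac12)\gamma.$$
Call $\gamma$ *good* if $\mathrm{Ric}_\gamma>(m-\frac12)\gamma$. The metrics $\gamma_m=k^{-2}g_{S^m}$, $m\ge2$, are good. We use three observations.

**(C1)** Cones are scale invariant. A modification of a bounded part of a cone, with a positive lower bound for $\mathcal R$ on that part, can be scaled into any neighbourhood of the vertex so that $\mathcal R>\lambda$ there.

**(C2)** Suppose two good metrics are joined by a smooth path of Ricci-positive metrics. Then one can pass, with $\mathcal R>0$, from either cone at small $r$ to the other at large $r$.

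Indeed, rescale the interior of the path so that it consists of good metrics $\gamma(t)$, and parametrize it to be constant for $t\le0$ and for $t\ge1$. Use $dr^2+r^2\gamma(\tau\log r)$ with the same weight. As $\tau\to0$, every rescaled dyadic annulus becomes uniformly $C^2$-close to an annulus in one of the cones.

**(C3)** On $C(\gamma_m)$, let $v'=b(\log r)/r$, where $0\le b\le1$ and $b'\le1/(8k)$. By (8), the eigenvalues of $r^2\mathcal R_p$ are
$$\tfrac14+p(b-b^2-b'),\qquad (m-1)(k^2-1)-\tfrac12-pb.$$
Both are at least $1/8$.

The next lemma is a variant of [HNW, Lemma 5.1].

**Lemma 8.** *Suppose $(h,w,v)$ satisfies $\mathcal R_p>\lambda h$ near a point $o$ of an $(m+1)$-manifold, with $m\ge2$. One can change the data in an arbitrarily small punctured neighbourhood of $o$, keeping this inequality, so that near $o$ the pair $(h,w)$ is $C(\gamma_m)$ and $v$ is constant. The new metric is at most twice the old one.*

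*Proof.* Use normal coordinates at $o$. Fix a smooth $\sigma_0:\mathbb R\to(0,1]$ equal to $1$ for $t\le0$ and to $e^{-t}$ for $t\ge1$. Put
$$\sigma=\sigma_0(\tau\log(r/s)),\qquad\alpha=1-(1-1/k)\sigma,$$
$$h_*=dr^2+\alpha^2r^2g_{S^m},\qquad w_*(r)=-\int_r^\infty\frac{\sigma(t)}{2t}\,dt.$$
By (8), the eigenvalues of $r^2\mathcal R(h_*,w_*)$ are
$$\frac\sigma2\Big(1-\frac\sigma2\Big)+O(\tau\sigma),\qquad (m-1)(\alpha^{-2}-1)-\frac\sigma2+O(\tau\sigma).$$
Since $\alpha^{-2}-1\ge2(1-\alpha)\ge\sigma$, we can fix $\tau$ so that both are at least $\sigma/8$. For $r\le s$ this model is $C(\gamma_m)$.

Write $u=(h,w,v)$ in coordinates. Let $\xi$ be a cutoff equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Define $\tilde u=(\tilde h,\tilde w,\tilde v)$ by
$$\tilde u=u(o)+\xi(r/s)\big(u-u(o)\big)+(h_*-g_{\rm Euc},\,w_*,\,0).$$
The $j$-th derivatives of the last summand are $O(\sigma r^{-j})$ for $j=1,2$, and $h_*-g_{\rm Euc}=O(\sigma)$. For $r\ge s$, the expansion in Step 2 of Lemma 6, with $\sigma$ in place of $U$, gives
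$$\mathcal R_p(\tilde u)-\lambda\tilde h=\mathcal R_p(u)-\lambda h+\mathcal R(h_*,w_*)+O(\sigma/r).$$
This also holds for $r\le s$. There $\sigma=1$, and $\xi(r/s)(u-u(o))$ has $j$-th derivatives $O(r^{1-j})$ for $j\le2$.

The gain $\sigma/(8r^2)$ dominates the error on a small ball $r\le\rho$, where $\rho$ is independent of $s$. On $\rho/2\le r\le\rho$ we have $\tilde u\to u$ smoothly as $s\to0$, so we can cut off there. The metric bound follows from $h_*\le g_{\rm Euc}$. ∎

**Lemma 9.** *Let $m\ge2$ and $2\le p\le k$.*

*(a) There is a smooth, rotationally symmetric weighted metric on $\mathbb R^{m+1}$ with $\mathcal R>0$ that is $C(\gamma_m)$ outside a compact set.*

*(b) For all sufficiently small $\delta$, the same holds for $\mathbb R^{m+1}\times S^p$ and $C(\gamma_m+\delta^2g_{S^p})$.*

*Proof.* (a) Take $dt^2+a(t)^2g_{S^m}$, where $a=\sin t$ near $0$, $a''<0$ on $(0,2)$, and $a=(t+t_0)/k$ for $t\ge2$. Put $r=t+t_0$. Let $f=1+\eta\phi$, where $\phi>0$ is constant near $t=0$ and equals $\sqrt r$ for $t\ge1$.

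The radial Ricci curvature is positive on $[0,1]$ and nonnegative afterwards, while $-f''/f>0$ for $t\ge1$. The spherical Ricci curvature is positive on $[0,2]$. For $t\ge2$, the spherical eigenvalue of $\mathcal R$ is at least $(k^2-\frac32)/r^2$. So $\mathcal R>0$ for small $\eta>0$.

As $r\to\infty$, $f/(\eta\sqrt r)\to1$ in the scale-invariant $C^2$ norm. We may therefore cut off the summand $1$ on a distant annulus.

(b) Take the metric from (a). Let $v$ be constant on a compact set containing the nonconical part. Further out, use (C3) with $b$ increasing slowly from $0$ to $1$. Then $\mathcal R_p>0$.

Add a constant to $v$ so that $e^v=\delta r$ for large $r$. For small $\delta$, the first term of (7) dominates the others, both on the compact part and on the conical end. ∎

### 5.2 Pinching a sphere

**Lemma 10.** *Let $2\le p\le k-3$ and $m=k-p-1$. Let $V$ be a small closed geodesic ball in a weighted $k$-manifold with $\mathcal R>\lambda h$. There are a smooth $p$-sphere $S\subset\operatorname{int}V$ and a weighted metric on $V\setminus S$ such that:*

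- *it satisfies $\mathcal R>\lambda$ and is unchanged near $\partial V$;*
- *a deleted tubular neighbourhood $(D^{m+1}\setminus0)\times S^p$ of $S$ is a neighbourhood of the vertex in a cone to which Lemma 9(b) applies;*
- *its intrinsic diameter is at most ten times the radius of $V$.*

*Proof.* Put $l=k-p-2\ge1$. Fix a smooth, concave, nondecreasing $\psi$ on $[0,\infty)$ that equals $\sin t$ near $0$ and is constant for $t\ge1$. Let $\psi_\delta(t)=\delta\psi(t/\delta)$. On $S^{k-1}$ consider
$$\gamma^\delta=k^{-1}\big(dt^2+\cos^2t\,g_{S^l}+\psi_\delta^2g_{S^p}\big),\qquad0\le t\le\pi/2.$$
The metric in parentheses has Ricci eigenvalues
$$l-p\frac{\psi_\delta''}{\psi_\delta},\qquad l+p\tan t\,\frac{\psi_\delta'}{\psi_\delta},\qquad -\frac{\psi_\delta''}{\psi_\delta}+(p-1)\frac{1-\psi_\delta'^2}{\psi_\delta^2}+l\tan t\,\frac{\psi_\delta'}{\psi_\delta}.$$
The first two are at least $1$. The third is at least a positive constant times $\delta^{-2}$. So $\gamma^\delta$ is good for small $\delta$. By the same formulas, linear interpolation from $\psi_\delta$ to $\sin t$ joins $\gamma^\delta$ to a round metric through Ricci-positive metrics.

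The region $\{1<r<2,\ t>\pi/4\}$ of $C(\gamma^\delta)$ is a warped product $\Omega^{m+1}\times S^p$, with metric $h_\Omega+\delta^2e^{2v}g_{S^p}$. The data $(h_\Omega,w,v)$ are *independent of $\delta$* and satisfy $\mathcal R_p>0$.

Apply Lemma 8 at a point $o\in\Omega$. In the new conical region, change $v$ by (C3), with $b$ nonincreasing, equal to $1$ near the vertex and to $0$ further out. We still have $\mathcal R_p>0$, and near $o$ the function $e^v$ is proportional to the distance from $o$.

Only now choose $\delta$. If it is small, the vertical eigenvalue (7), with $v+\log\delta$ in place of $v$, is positive throughout the modified region. Also, the cone around $S=\{o\}\times S^p$ is one to which Lemma 9(b) applies.

By (C2), change the link from $\gamma^\delta$ to $\gamma_{k-1}$, both in $\{r>3\}$ and in $\{r<\frac12\}$. Fill in the vertex $r=0$ using Lemma 9(a). We obtain a weighted metric on $\mathbb R^k\setminus S$ that is $C(\gamma_{k-1})$ outside a bounded set. On each bounded set, $\mathcal R$ has a positive lower bound.

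Finally, apply Lemma 8 with $p=0$ at the centre of $V$, and insert a sufficiently small copy of this model by (C1). The diameter bound follows from the metric bound in Lemma 8. ∎

### 5.3 Iteration

List all pairs $(O_j,p_j)$, where $O_j$ belongs to a countable base of nonempty open subsets of $X$ and $2\le p_j\le k-3$. Repeat each pair infinitely often.

Start with $(h,0)$. At step $j\ge1$, use Lemma 10 to pinch a $p_j$-sphere $S_j$ in a ball
$$V_j\subset O_j\setminus(S_1\cup\dots\cup S_{j-1}).$$
The new length metric extends to a continuous pseudodistance $d_j$ on $X$ that vanishes on each of $S_1,\dots,S_j$. Given $\epsilon_j>0$, we can take $V_j$ so small that its intrinsic diameter is at most $\epsilon_j$ both before and after the change. Replacing the part of a path between its first and last visits to $V_j$ gives $|d_j-d_{j-1}|\le\epsilon_j$.

Let $Y_j$ be the metric quotient of $(X,d_j)$. Replace its cone tips by arbitrarily small copies of the fillings in Lemma 9(b). This restores the tubular neighbourhoods of the $S_i$. We get smooth weighted metrics *on $X$* with $\mathcal R>\lambda$ and compactly supported $w$, converging to $Y_j$. Each is $(\lambda,\mu)$-admissible for some $\mu$. By Lemma 5, $Y_j\in\mathcal L(X\times S^q,\lambda)$.

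Take $\sum\epsilon_j\le\epsilon$. Then $d_j$ converges uniformly to a pseudodistance $d_\infty$. Its metric quotient $Y$ belongs to $\mathcal L(X\times S^q,\lambda)$ and satisfies $d_{GH}(X,Y)\le\epsilon$. The quotient map $X\to Y$ is continuous and onto.

It remains to choose the $\epsilon_j$ so that homology survives. The sphere $S_j$ bounds a singular disc in $V_j$, which descends to a map $a_j:S^{p_j+1}\to Y$. Let
$$\phi_j:X\to S^{p_j+1}\subset\mathbb R^{p_j+2}$$
be a smooth Pontryagin–Thom map of a meridian sphere of $S_j$. We take it constant outside a compact subset of $\operatorname{int}V_j\setminus S_j$. Its degree on the disc is the linking number $\pm1$. It is $L_j$-Lipschitz for $d_j$, for some $L_j>0$.

Choose the later errors so that $\sum_{i>j}\epsilon_i\le1/(10kL_j)$. Define, componentwise,
$$\bar\phi_j^{\,a}(x)=\inf_{y\in X}\big(\phi_j^a(y)+L_jd_\infty(x,y)\big).$$
Each component is an $L_j$-Lipschitz function on $Y$ and is within $1/(10k)$ of $\phi_j^a$. So $\bar\phi_j/|\bar\phi_j|:Y\to S^{p_j+1}$ is continuous and has degree $\pm1$ on $a_j$.

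If $i>j$, the image of $a_i$ has diameter at most $1/(10kL_j)$. Its composition with this map is therefore null-homotopic.

For each fixed $p$, it follows that the classes $[a_j]$ with $p_j=p$ are linearly independent in $H_{p+1}(Y)$: test a relation with the map of smallest index. Every nonempty open subset of $Y$ contains the images of infinitely many of these $a_j$. This proves Theorem 2. ∎

## 6. Proof of Theorem 4

Rescale so that $\mathrm{Ric}\ge-(n-1)$, and put $k=\dim Y$. A *$j$-cochain at scale $r$* is a real function on $(j+1)$-tuples of diameter less than $r$. Let $\delta$ be the usual coboundary. For a compact metric space, the direct limit of the resulting cohomology as $r\to0$ is Alexander–Spanier cohomology, which equals Čech cohomology [Sp, Chapter 6].

Suppose the inequality fails. Pass to a subsequence with $b_2(M_i)$ constant. There are $R\le1$ and a finite-dimensional space $W$ of $2$-cocycles on $Y$ at scale $10R$ such that $W$ injects into $\check H^2(Y;\mathbb R)$ and
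$$\dim W>b_2(M_i)+n-k.$$
Write $M=M_i$ with $i$ large. Let $\phi:M\to Y$ and $\psi:Y\to M$ be almost inverse Gromov–Hausdorff approximations. For $c\in W$, the cocycle $\bar c=\phi^*c$ is defined at scale $9R$.

The kernel $W_0$ of $W\to H^2(M;\mathbb R)$ has dimension greater than $n-k$. Choose, linearly in $c\in W_0$, a $1$-cochain $\beta$ with $\delta\beta=\bar c$ at some small scale. This scale may depend on $i$. We shall find a nonzero $c\in W_0$ for which $\bar c$ is a coboundary at a scale independent of $i$.

**Step 1: local periods.** On $B_R(x)$ put $\gamma_x(a,b)=\bar c(x,a,b)$. The cocycle identity gives
$$\delta\gamma_x=\bar c,\qquad\gamma_x-\gamma_{x'}=\delta\big(\bar c(x,x',\cdot)\big)\ \text{ on }B_R(x)\cap B_R(x').\tag{9}$$
Thus $\beta-\gamma_x$ is a $1$-cocycle at a small scale.

For a path $\sigma$ from $a$ to $b$ in $B_R(x)$, let $I_x(\sigma)$ be the sum of this cocycle along a sufficiently fine subdivision. It is independent of the subdivision, additive, and invariant under homotopies in $B_R(x)$ with fixed endpoints. By (9),
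$$J(\sigma)=I_x(\sigma)+\gamma_x(a,b)$$
does not depend on $x$. For a loop, the *period* $\theta(\sigma)=I_x(\sigma)$ does not depend on $x$ either. It defines a homomorphism $\pi_1(B_R(x))\to\mathbb R$ that is linear in $c$.

Choose base points $x_i\in M_i$ converging to a point of $Y$. By (F2), there is $r_0\in(0,R/10]$, independent of $i$, such that the vanishing of $\theta$ on all loops in $B_{r_0}(x_i)$ imposes at most $n-k$ linear conditions. Choose a nonzero $c\in W_0$ that satisfies them.

**Step 2: propagation.** *For $0<r\le R/10$ there is $r'=r'(n,R,r)\in(0,r]$ with the following property. If $\theta$ vanishes on loops of length at most $r$ at $x$, then it vanishes on loops of length at most $r'$ at any $x'$ with $d(x,x')\le R/10$.*

Consider the cover of $B_R(x)$ associated with $\ker\theta$. Its deck group embeds in $\mathbb R$ and so is torsion free. Distinct lifts of $x$ are at distance at least $r$.

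A loop at $x'$ of length at most $r'$ with nonzero period gives a deck transformation $g\ne1$ and a lift $\hat x$ with
$$d(\hat x,g^j\hat x)\le R/5+jr'.$$
For $0\le j\le R/(10r')$, the balls $B_{r/2}(g^j\hat x)$ are disjoint and isometric. They lie in the relatively compact ball $B_{R/2}(\hat x)$. Bishop–Gromov comparison gives
$$\frac R{10r'}\le\frac{v(R/2)}{v(r/2)},$$
where $v(t)$ is the volume of a ball of radius $t$ in hyperbolic $n$-space. This is false for small $r'$, which proves the claim.

The diameters of the $M_i$ are bounded. Applying the claim a bounded number of times gives $r_*>0$, independent of $i$, such that $\theta$ vanishes on every loop of length at most $r_*$.

**Step 3: a primitive at a fixed scale.** For $d(a,b)<r_*/3$, choose a shortest path $\sigma_{ab}$ and put $\bar\beta(a,b)=J(\sigma_{ab})$. On a triple of diameter less than $r_*/3$, (9) shows that $\delta\bar\beta-\bar c$ is the period of the geodesic triangle. This period is zero.

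Thus $\phi^*c$ is a coboundary at scale $r_*/3$. For large $i$, $\psi^*\phi^*c$ is then a coboundary on $Y$ at scale $r_*/4$. Since $\phi\psi$ is uniformly close to the identity, the usual prism operator shows that $c$ and $\psi^*\phi^*c$ are cohomologous at that scale. Hence $c$ vanishes in $\check H^2(Y;\mathbb R)$, contradicting the choice of $W$. ∎
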